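# The law of large numbers for superlinear last passage percolation and greedy lattice animals

Claude

*Autonomous unpublished manuscript*

**Abstract.** For i.i.d. weights with a critical heavy tail, last passage times and greedy lattice animals grow superlinearly, at a rate known only up to constant factors. We find their exact first-order asymptotics in every dimension. The last passage shape is a multiple of $(x_1\cdots x_d)^{1/d}$. Greedy animals and greedy paths have the same constant, which is given by the extinction time of the cube under the affine normal flow. We also characterize all nonnegative weight distributions for which the last passage time satisfies a law of large numbers.

## 1. Introduction

Let $d\ge2$ and let $(X_z)_{z\in\mathbb Z^d}$ be i.i.d. nonnegative weights, not almost surely zero, with tail $\bar F(w)=\mathbb P(X>w)$. We study three maximal total weights:

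- $L(x)$, over directed lattice paths from $0$ to $\lfloor x\rfloor$. We write $L_n=L(n\mathbf 1)$, where $\mathbf 1=(1,\dots,1)$.
- $M_n$, over self-avoiding paths from $0$ with at most $n$ sites.
- $N_n$, over connected sets (animals) that contain $0$ and have at most $n$ sites.

Put $q=2d/(d+1)$, $\Pi(x)=(x_1\cdots x_d)^{1/d}$, and
$$a(w)=\big(w^d\bar F(w)\big)^{\frac2{d+1}},\qquad J(w)=\int_0^w a(s)\frac{ds}s,$$
$$b_n=\inf\{w\ge0:\bar F(w)\le n^{-d}\},\qquad A_n=J(b_n)^{1/q}.$$

### Previous results

Cox, Gandolfi, Griffin and Kesten [CGGK, GK] proved linear laws of large numbers under a moment condition. Martin [M1, M2] weakened it to $\int\bar F^{1/d}<\infty$. In the plane, Hambly and Martin [HM] obtained random scaling limits for tails of index less than $2$.

For the critical tail $\bar F(w)\sim cw^{-d}$, Ganguly, Ginsburg and Nam [GGN] proved concentration and a lower bound of order $n(\log n)^{1/q}/\log\log n$. They asked for the true growth rate. The best results are due to Baslingker, Spivak and Virág [BSV1, Theorem 4; BSV2, Theorem 2]. Up to constants depending on $d$,
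$$\lim_n\frac{\mathbb EL_n}n\asymp J(\infty)^{1/q},\qquad \mathbb EL_n\asymp\mathbb EN_n\asymp nA_n+n^d\int_{b_n}^\infty\bar F. \tag{1}$$
In the critical case this gives $\mathbb EL_n\asymp n(\log n)^{1/q}$. It leaves open whether $L_n$, $M_n$ and $N_n$ converge on that scale, and to what.

### New results

Two constants enter the answer.

**The constant $\kappa_d$.** Take a marked Poisson process on $\mathbb R\times\mathbb R^{d-1}$ with intensity $\mathrm{Leb}\otimes m$. Let $g(t)$ be the expected maximum, over graphs $y(\cdot)$ from $(0,0)$ to $(t,0)$, of the collected marks minus $\frac12\int|\dot y|^2$. This is the parabolic model of [BCK, BSV1]. Let $\mu(m)=\lim g(t)/t$. With $m^\Lambda$ the measure of density $d\cdot w^{-d-1}$ on $(1,\Lambda]$, set
$$\kappa_d=\lim_{\Lambda\to\infty}\frac{\mu(m^\Lambda)}{\log\Lambda}.$$

**The constant $\tau_\square$.** The affine normal flow moves the boundary of a convex body inward with speed equal to its Gauss curvature to the power $1/(d+1)$. Let $\tau_\square$ be the time at which $[-1,1]^d$ shrinks to a point (see Section 4).

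**Theorem 1.** *The limit $\kappa_d$ exists and lies in $(0,\infty)$. Suppose that $\bar F$ is regularly varying with index $-d$ and that $J(\infty)=\infty$. Put $B_n=n(\kappa_dJ(b_n))^{1/q}$. Then for $x\in(0,\infty)^d$, in $L^1$,*
$$\frac{L(nx)}{B_n}\to\sqrt d\,q^{1/q}\,\Pi(x),\qquad \frac{M_n}{B_n}\to\tau_\square^{-1/q},\qquad\frac{N_n}{B_n}\to\tau_\square^{-1/q}.$$
*If $\bar F(w)\sim cw^{-d}$, then $B_n\sim c^{1/d}n(\kappa_d\log n)^{1/q}$ and the convergence is also almost sure.*

For example, if $d=2$ and $\bar F(w)\sim cw^{-2}$, then almost surely
$$L(nx_1,nx_2)\sim(4\kappa_2/3)^{3/4}\sqrt{2c\,x_1x_2}\;n(\log n)^{3/4}.$$

The second theorem does not assume regular variation of the tail.

**Theorem 2.**

*(i) If $J$ is unbounded and slowly varying, then for $x\in(0,\infty)^d$, in $L^1$,*
$$\frac{L(nx)}{\mathbb EL_n}\to\Pi(x),\qquad\frac{M_n}{\mathbb EL_n},\ \frac{N_n}{\mathbb EL_n}\to\frac1{\sqrt d\,(q\tau_\square)^{1/q}}.$$

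*(ii) There are constants $c_n$ with $L_n/c_n\to1$ in probability if and only if $J$ is slowly varying.*

So every superlinear law of large numbers for $L_n$ has the same limit shape. In this regime $M_n\sim N_n$. By contrast, the two linear growth constants differ for unbounded weights satisfying the moment condition of [CGGK] (Lee [L]). We do not have closed forms for $\kappa_d$ or $\tau_\square$.

### Method and credits

We build on Verges's proof of large deviation estimates for continuous greedy animals [V]. His lower bounds concatenate paths confined to disjoint diamonds. His upper bounds cut a path into pieces with discretized endpoints, decouple the pieces, and sum over skeletons. Self-bounding supplies concentration.

We iterate these operations across scales of weights. A step $v$ is charged a convex cost $h(v)$, and the weights are revealed in blocks, from light to heavy. Locally each block is a parabolic model. It lowers the effective cost by a multiple of $(\det\nabla^2h|_{v^\perp})^{-1/(d+1)}$, which is one time step of the affine normal flow. The volume-preserving symmetries of a Poisson process already suggest the form $\Pi$, and the flow determines the constants.

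Recursive path refinement appears in [GGN, BSV1]. Lemmas 2 and 3 below follow arguments of [BSV1, BSV2]. Approximate additivity across scales was used by Otto, Palmieri and Wagner [OPW] for curves in a Brownian potential. It led to sharp constants for planar Euclidean isoperimetric and matching problems [COP, COPW].

**Conventions.** Constants $c,C$ depend only on $d$ and on the flow under consideration. Further dependence is indicated, as in $C_\varepsilon$. Always $0<\varepsilon<1/100$. For a polygonal path or tree $\pi$ and a function $f$, we write $f(\pi)$ for the sum of $f$ over the edge vectors. We write $W(\pi)$ for the total mark of the Poisson points at its vertices, each counted once.

## 2. A decomposition inequality

Let $\mathcal P$ be a Poisson process with $\sigma$-finite diffuse intensity. A *cost* is a measurable function $c$ from finite sets to $(-\infty,\infty]$ that is increasing under inclusion and has $c(\emptyset)<\infty$. For bounded $\phi\ge0$ put
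$$F^c_\phi=\sup_{S\subset\mathcal P\text{ finite}}\Big(\sum_{x\in S}\phi(x)-c(S)\Big).$$

The next lemma replaces the BK inequality used in [V]. It is a version with costs of the self-bounding inequality [BLM, Theorem 6.12]; see also [S].

**Lemma 1.** *For a countable family of costs, $\beta>0$ and $\phi^\beta=(e^{\beta\phi}-1)/\beta$,*
$$\mathbb E\sup_cF^c_\phi\le\frac1\beta\log\sum_c\exp\big(\beta\,\mathbb EF^c_{\phi^\beta}\big).$$

*Proof.* By Jensen's inequality and rescaling, it suffices to prove $\log\mathbb Ee^{F_\phi}\le\mathbb EF_{e^\phi-1}$ for one cost.

First replace $\mathcal P$ by independent $Y_1,\dots,Y_n$, each either a single point or absent. An absent point has reward $0$. Fix all variables except one, $Y$, and give the fixed points arbitrary rewards. The supremum then equals $F_0+(\phi(Y)-\gamma(Y))^+$, where $F_0$ is its value without $Y$. Here $\gamma(Y)\in[0,\infty]$ because $c$ is increasing, and $\gamma$ does not depend on the reward of $Y$.

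For $x,\gamma\ge0$ we have $e^{(x-\gamma)^+}-1\le(e^x-1-\gamma)^+$. Since $\log u\le u-1$,
$$\log\mathbb E_Ye^{F_0+(\phi(Y)-\gamma(Y))^+}\le\mathbb E_Y\big[F_0+(e^{\phi(Y)}-1-\gamma(Y))^+\big].$$

Let $F^{(i)}$ use the reward $e^\phi-1$ for $Y_1,\dots,Y_i$ and $\phi$ for the rest. The last inequality and the convexity of $Z\mapsto\log\mathbb Ee^Z$ show that
$$\mathbb E_{Y_1,\dots,Y_i}\log\mathbb E_{Y_{i+1},\dots,Y_n}e^{F^{(i)}}$$
is nondecreasing in $i$. Comparing $i=0$ with $i=n$ gives the claim.

For a Poisson process of finite intensity, give the points independent uniform labels in $[0,1)$. Keep the point with the smallest label in each interval $[(i-1)/n,i/n)$. The kept points are independent and form a subset of $\mathcal P$ that equals $\mathcal P$ for large $n$. Monotonicity and Fatou's lemma give the claim. Monotone convergence handles $\sigma$-finite intensity. ∎

In our applications a skeleton prescribes the endpoints of several pieces. Up to an additive constant, $c(S)$ is the least total price of such pieces that together visit $S$. Then $F^c_{\phi^\beta}$ is at most the sum of the optimal values of the separate pieces, plus the constant. The pieces may overlap.

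## 3. The parabolic model

For $z=(t,y)\in\mathbb R\times\mathbb R^{d-1}$ and $0<R\le\infty$, let
$$\mathcal E_R(z)=\sup_{|p|\le R}\big(p\cdot y-|p|^2t/2\big),\qquad\mathcal E=\mathcal E_\infty .$$
These functions are nonnegative, sublinear and increasing in $R$. If $t>0$ and $|y|\le Rt$, then $\mathcal E_R(z)=|y|^2/2t$. If $t\le0$ and $z\ne0$, then $\mathcal E(z)=\infty$.

Take Poisson points with intensity $\mathrm{Leb}\otimes m$. A *chain* is a polygonal path whose interior vertices are distinct Poisson points, and $\#\pi$ is their number. Put
$$g_R(z)=\mathbb E\sup_{\pi:0\to z}\big[W(\pi)-\mathcal E_R(\pi)\big],\qquad g(t)=g_\infty(t,0).$$
By sublinearity, the supremum is the same over chains as over all polygonal paths. The function $g_R(t,0)$ is nondecreasing in $t\ge0$. The function $g$ is superadditive, so $g(t)\le\mu(m)t$.

A shear gives $g_\infty(t,y)=g(t)-|y|^2/2t$. Rescaling $t$ and $y$ gives the following rule. If the intensity is multiplied by $\rho$, the marks by $w$ and $\mathcal E$ by $\gamma$, then
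$$g(t)\ \text{ becomes }\ w\,g(\gamma^{1-q}\alpha t/w),\qquad\alpha=(w^d\rho)^{2/(d+1)}. \tag{2}$$

For $b\ge1$, let $\mathcal M_b$ be the set of measures on $(0,b]$ of mass at most $1$.

**Lemma 2.** *For $B,\eta>0$ there is $R_0=R_0(B,\eta)$ such that, for $R\ge R_0$ and any $m$ of mass at most $1$,*
$$\mathbb E\sum_{\text{chains }\pi:0\to(t,y)}e^{B\#\pi-\eta\mathcal E_R(\pi)}\le2e^{\eta(R_0^2t/4-|y|)}.$$

*Proof.* $\mathcal E_{R_0}$ is the support function of $\{(s,p):-R_0^2/2\le s\le-|p|^2/2\}$. For $R_0\ge4$ and any unit vector $\hat y$, this set contains the ball of radius $R_0/4$ about $(-R_0^2/4,\hat y)$. Take $\hat y$ in the direction of $y$. A chain with steps $\Delta_i$ then satisfies
$$\mathcal E_R(\pi)\ge-R_0^2t/4+|y|+\tfrac14R_0\sum_i|\Delta_i|.$$
Drop the last step from the sum and apply the Mecke formula. The prefactor is $\sum_{n\ge0}\big(e^B\int e^{-\eta R_0|z|/4}dz\big)^n$, which is at most $2$ for large $R_0$. ∎

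By Jensen's inequality, the logarithm of this bound dominates $\mathbb E\sup_\pi[B\#\pi-\eta\mathcal E_R(\pi)]$. Together with (2), this gives $\mu\le Cb^q$ on $\mathcal M_b$.

**Lemma 3** ([BSV1]). *For $w>0$,*
$$\mu(m)\ge c\sum_{i\ge0}\alpha_i',\qquad \alpha'_i=\big((2^iw)^d\,m(2^iw,2^{i+1}w]\big)^{2/(d+1)}.$$

*Proof.* By (2), take $w=1$. Call the marks in $(2^i,2^{i+1}]$ class $i$. With unit intensity and all marks $1/2$, superadditivity gives $g(t)\ge ct-1/4$. By (2), class $i$ with its marks replaced by $2^{i-1}$ has value at least $c\alpha_i't-2^{i-2}$.

We show by induction that the classes below $i$ have value at least $ct\sum_{l<i}\alpha'_l-2^{i-1}$. Take the optimal chain for the reduced class $i$, and refine each step using the lower classes and a shear. Each step loses $2^{i-1}$. The unused parts of the class $i$ marks pay for all steps but one. The total loss is at most $2^{i-2}+2^{i-1}\le2^i$. ∎

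Call a chain *$R$-tame* if every step has $\Delta t\ge1/R$ and $|\Delta y|\le R\Delta t$.

**Lemma 4.**

*(a) Given $\varepsilon$ and $b$, for all large $R$, all $m\in\mathcal M_b$ and all $t\ge0$,*
$$g_R(t,0)\le\big((1+C\varepsilon)\mu(m)+1\big)t+1.$$

*(b) There are $C_1=C_1(\varepsilon)$ and, for $D\ge1$, $C_2=C_2(\varepsilon,D)$ with the following property. Given $b\ge D$ and $T>0$, for all large $R$ and all $m\in\mathcal M_b$,*
$$\mathbb E\max_{\substack{\pi:0\to(T,0)\\ R\text{-tame}}}\big[W(\pi)-D(\#\pi+1)-(1+\varepsilon)\mathcal E(\pi)\big]\ge\big((1-C\varepsilon)\mu(m)-C_2\big)T-C_1b .$$

*(c) $\mu$ is continuous on $\mathcal M_b$ under weak convergence.*

*Proof.* **Step 1: finite volume.** Realize every $m\in\mathcal M_b$ on one unit-rate process with i.i.d. marks in $[0,b]$, allowing the mark $0$. Fix $z=(t,y)$ with $t>0$. By Lemma 2,
$$Z=\sum_{\pi:0\to z} e^{b\#\pi-\mathcal E_{R_0}(\pi)}$$
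is integrable for a suitable $R_0$. So only finitely many chains satisfy $b\#\pi-\mathcal E_{R_0}(\pi)\ge-\mathcal E(z)$. This finite set contains every maximizer, for all marks and all $R\ge R_0$.

For each chain, $\mathcal E_R(\pi)$ either equals $\mathcal E(\pi)$ for large $R$ or tends to infinity. Hence the suprema for $R$ and for $\infty$ agree beyond a random threshold that does not depend on the marks. Both lie in $[-\mathcal E(z),\log Z]$. Therefore
$$g_R(z)\to g_\infty(z)\quad\text{uniformly on }\mathcal M_b. \tag{3}$$
Every chain of finite energy is $R$-tame for large $R$. By the same argument, the tameness restriction in (b) costs at most $1$ for large $R$, uniformly on $\mathcal M_b$.

**Step 2: cutting.** Fix $T>0$ and put $T'=(1+2\varepsilon)T$, $s=\sqrt{\varepsilon Tb}$ and $\beta=\varepsilon/b$. Cut a path from $0$ to $(nT,0)$ where it first reaches $t=iT$, for $0<i<n$. Round the transversal positions of the cuts to $y_i\in s\mathbb Z^{d-1}$, with $y_0=y_n=0$.

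Extend the $i$th piece by two segments, so that it runs from $((i-1-\varepsilon)T,y_{i-1})$ to $((i+\varepsilon)T,y_i)$. This adds at most $db$ to its energy.

Apply Lemma 1 with skeletons $(y_i)$. For $w\le b$ we have $(e^{\beta w}-1)/\beta\le(1+\varepsilon)w$. Writing $g^+_R$ for the model with marks multiplied by $1+\varepsilon$, we get
$$g_R(nT,0)\le n\Sigma_R,\qquad\Sigma_R=db+\frac1\beta\log\sum_{y\in s\mathbb Z^{d-1}}e^{\beta g_R^+(T',y)}. \tag{4}$$
The quantity $\beta s^2/T'$ depends only on $\varepsilon$. The shear formula and (2) therefore give
$$\Sigma_\infty\le(1+\varepsilon)\,g\big((1+\varepsilon)^{q-1}T'\big)+C_\varepsilon b. \tag{5}$$
Let $n\to\infty$ in (4) with $R=\infty$. Since $T$ is arbitrary,
$$g(t)\ge(1-C\varepsilon)\mu t-C_\varepsilon b\qquad(t>0). \tag{6}$$

**Proof of (a).** By (5), choose $T=T(\varepsilon,b)$ with $\Sigma_\infty\le((1+C\varepsilon)\mu+1/4)T$. Lemma 2 gives $g^+_R(T',y)\le C_{b,T}-|y|$ for large $R$. With (3), this shows that $\Sigma_R\to\Sigma_\infty$ uniformly on $\mathcal M_b$. So (4) and monotonicity in $t$ give (a) for $t\ge T/\varepsilon$. For $t\le T/\varepsilon$, use monotonicity, (3) on a fine finite grid of times, and $g(t)\le\mu t$ with $\mu\le Cb^q$.

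**Proof of (b).** We have
$$\sup[W-(1+2\varepsilon)\mathcal E]\le\sup[W-D\#-(1+\varepsilon)\mathcal E]+\sup[D\#-\varepsilon\mathcal E].$$
The left side has mean at least $(1-C\varepsilon)\mu T-C_\varepsilon b$, by (2) and (6). The last term has mean at most $1+C_2T$, by Lemma 2. Step 1 and $D\le b$ finish the proof.

**Proof of (c).** Along a weakly convergent sequence, couple the marks so that they converge almost surely. By Step 1 and dominated convergence, $g(t)$ is continuous in $m$. By (6), $g(t)/t\to\mu$ uniformly on $\mathcal M_b$. ∎

## 4. Flows and blocks

### Flows

Let $h$ be smooth and positively $1$-homogeneous on an open cone $\Omega\subset\mathbb R^d\setminus\{0\}$. Suppose that $Q_u=\nabla^2h(u)|_{u^\perp}$ is positive definite for all unit $u\in\Omega$. Define
$$\mathcal S[h](v)=|v|\,(\det Q_{v/|v|})^{-1/(d+1)}.$$
A *flow* is a jointly smooth family $(H_\tau)_{0\le\tau\le\tau_*}$ of such functions satisfying
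$$\partial_\tau H_\tau=-\mathcal S[H_\tau],$$
together with a closed convex cone $\mathcal C\subset\Omega\cup\{0\}$. Homogeneous functions are set to $0$ at the origin. We use two kinds of flow.

**Bodies.** For support functions, this equation is the affine normal flow. We use the following facts [C, A]. A smooth convex body $K$ of positive curvature has a unique smooth, positively curved evolution. It shrinks to a point at a finite time $\tau(K)$, and inclusions are preserved.

If $K=-K$, its evolving support functions are norms. They form a flow with $\mathcal C=\mathbb R^d$ for every $\tau_*<\tau(K)$. Scaling gives $\tau(\gamma K)=\gamma^q\tau(K)$. Taking extrema over smooth, symmetric, positively curved bodies, we may therefore define
$$\tau_\square=\sup_{K\subset[-1,1]^d}\tau(K)=\inf_{K\supset[-1,1]^d}\tau(K).$$

**The orthant.** The adjugate of $\nabla^2h(v)$ equals $\mathcal S[h](v)^{-(d+1)}vv^{\mathsf T}$. Hence $\mathcal S[h\circ P]=\mathcal S[h]\circ P$ whenever $\det P=1$. Also $\mathcal S[\gamma h]=\gamma^{1-q}\mathcal S[h]$, and adding a linear function to $h$ does not change $\mathcal S[h]$.

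For $h=-\Pi$ and $u=\mathbf 1/\sqrt d$ one computes $Q_u=d^{-1/2}I$. Diagonal matrices of determinant $1$ then give $\mathcal S[-\Pi]=d^{q/2}\Pi$ on the open orthant. Thus
$$-\omega(\tau)\Pi(v),\qquad\omega(\tau)=\sqrt d\,(q\tau)^{1/q}, \tag{7}$$
solves the equation for $\tau>0$. This solution corresponds to Calabi's affine sphere.

For any flow, compactness gives the following. If $\tau'-\tau\ge0$ is small enough in terms of $\varepsilon$, then on $\mathcal C$,
$$(1+\varepsilon)^{-1}(\tau'-\tau)\mathcal S[H_\tau]\le H_\tau-H_{\tau'}\le(1+\varepsilon)(\tau'-\tau)\mathcal S[H_\tau]. \tag{8}$$

### Blocks

Let $\nu$ be a measure on $(0,\infty)$ with unbounded support and mass at most $1$. Fix $\Lambda\ge2$, $\lambda>0$ and $w_j=w_0\Lambda^j$ for $0\le j\le k$. Take Poisson points in $\mathbb R^d$ with intensity $\mathrm{Leb}\otimes\nu$, and keep only the marks in $(w_0,w_k]$. *Block $j$* consists of the points with marks in $(w_j,w_{j+1}]$. Put
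$$\rho_j=\nu(w_j,\infty),\qquad\alpha_j=(w_j^d\rho_j)^{2/(d+1)},\qquad\sigma_j^2=\alpha_j\lambda^{-q}.$$
Let $m_j\in\mathcal M_\Lambda$ be the image of $\rho_j^{-1}\nu|_{(w_j,w_{j+1}]}$ under $w\mapsto w/w_j$. Define
$$\mu_j=\mu(m_j)\le C\Lambda^q,\qquad\theta=\sum_{j<k}\alpha_j\mu_j,\qquad\zeta=\sum_{j<k}\alpha_j .$$
The elapsed flow time will be $\theta\lambda^{-q}$. The quantity $\zeta$ controls the errors at block boundaries.

### Normal coordinates

Given $j$, $h=H_\tau$ and a unit vector $u\in\mathcal C$, identify $u^\perp$ with $\mathbb R^{d-1}$ and set
$$s=\sigma_j\,\mathcal S[h](u)^{1/2},\qquad\ell=\frac{w_j}{\lambda s^2},\qquad\Psi(t,y)=\ell\,(tu+sQ_u^{-1/2}y).$$
Then $|\det\Psi|=(w_j/\lambda)^d\sigma_j^{-(d+1)}=1/\rho_j$. In these coordinates, with marks divided by $w_j$, block $j$ has intensity exactly $\mathrm{Leb}\otimes m_j$. Since $\rho_j\le1$, we have $\ell\to\infty$ uniformly as $\sigma_j\to0$. Moreover,
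$$v=\Psi(t,0),\ t\ge0\quad\Longrightarrow\quad w_jt=\lambda\sigma_j^2\,\mathcal S[h](v). \tag{9}$$

Define the normalized excess cost
$$f(z)=\frac\lambda{w_j}\big[h(\Psi z)-\nabla h(u)\cdot\Psi z\big].$$
For $v$ as in (9), Euler's identity gives $h(v)=\nabla h(u)\cdot v$. So every path $\pi$ from $0$ to $v$ satisfies
$$\lambda\big(h(\pi)-h(v)\big)=w_j\,f(\Psi^{-1}\pi). \tag{10}$$

**Lemma 5.** *Given $\varepsilon$ and $R<\infty$, the following hold for small $\sigma_j$, uniformly in $\tau$ and $u$.*

*(i) $f\le(1+\varepsilon)\mathcal E$ on $\{|y|\le Rt\}$.*

*(ii) $f\ge(1-\varepsilon)\mathcal E_R$ on $\Psi^{-1}\mathcal C$.*

*(iii) If the $H_\tau$ are norms, then $(\lambda/w_j)h(\Psi z)\ge2\big(\mathcal E_R(z)+\mathcal E_R(-z)\big)$ for all $z$.*

*Proof.* For any fixed $R'$, Taylor's theorem gives $f=(1+O(sR'))\mathcal E$ on $\{|y|\le R't\}$. This proves (i), and also (ii) in that region.

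For small $c$, the function $h-c|\cdot|$ is convex on $\mathcal C$. Hence $h(x)-\nabla h(u)\cdot x\ge c(|x|-x\cdot u)$ there. In normal coordinates this gives
$$f(z)\ge \frac{c|y|^2}{t+s|y|}\quad(t\ge0),\qquad f(z)\ge \frac{c|z|}s\quad(t<0).$$
We have $\mathcal E_R\le R|y|$ for $t\ge0$, and $\mathcal E_R\le C_R|z|$ everywhere. Taking $R'$ large and then $s$ small proves (ii). The left side of (iii) is at least $c|z|/s$, which proves (iii). ∎

## 5. The upper bound

We treat two cases together.

- *Directed case:* a *connection* is a polygonal path with all steps in $\mathcal C$.
- *Tree case:* $\mathcal C=\mathbb R^d$ and the $H_\tau$ are norms. A *connection* from $x$ to $y$ is a finite tree with vertices placed in $\mathbb R^d$, including two terminal vertices at $x$ and $y$. Positions may coincide.

**Proposition 6.** *Fix a flow and $\delta\in(0,1)$. There is $C_*$, and for each $\Lambda\ge C_*$ there is $\sigma_*>0$, such that the following holds for all $\nu,w_0,k,\lambda$. If $\max_{j<k}\sigma_j\le\sigma_*$ and $(1+\delta)\theta+C_*\zeta\le\tau_*\lambda^q$, then for every $v\in\mathcal C$,*
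$$\mathbb E\sup_{\text{connections }\xi:0\to v}\big[W(\xi)-\lambda H_0(\xi)\big]\le-\lambda H_{\tau_*}(v)+w_k .$$

*Proof.* The parameters are chosen in the order $\varepsilon,C_*,\Lambda,R,\sigma_*$. Put $\tau_0=0$ and
$$\tau_{j+1}=\tau_j+\sigma_j^2\big((1+\delta)\mu_j+C_*\big),$$
so that $\tau_k\le\tau_*$. Let $\phi_j(w)=w+\varepsilon w^2/w_j$. Let $U_j(v)$ be the expected supremum in the statement when only marks $w\le w_j$ count, each with reward $\phi_j(w)$. We prove by induction that
$$U_j(v)\le-\lambda H_{\tau_j}(v)+w_j\qquad(v\in\mathcal C). \tag{11}$$
The case $j=k$ implies the proposition. The case $j=0$ follows from sublinearity of $H_0$.

Assume (11) for $j$. Put $h=H_{\tau_j}$ and $\beta=\varepsilon/(8w_j)$. For $w\le w_j$, since $\Lambda\ge2$,
$$\phi_{j+1}^\beta(w)\le\phi_{j+1}(w)+\beta\phi_{j+1}(w)^2\le\phi_j(w). \tag{12}$$

**Step 1: skeletons.** Suppose that $\xi$ visits $n$ points of block $j$. In the directed case, its skeleton $\mathsf T$ is the path from $0$ to $v$ through these points.

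In the tree case, choose one vertex at each of these points. Take the minimal subtree containing the chosen vertices and the terminals, and suppress its other vertices of degree $2$. The remaining unchosen, nonterminal vertices have degree at least $3$. Call them *junctions*. There are at most $n$ of them. Move each junction to a nearest point of $(w_j/\lambda)\mathbb Z^d$. The result is the skeleton $\mathsf T$, which has at most $2n+1$ edges.

In both cases $\xi$ splits into connections, one for each edge of $\mathsf T$. A subtree hanging off the minimal subtree is assigned to a piece that it touches. Joining the pieces to the moved junctions adds at most $Cw_j(n+1)$ to $\lambda H_0(\xi)$.

Condition on block $j$. There are then countably many skeletons. Apply Lemma 1 to the lighter points, and use (12) and (11) on each edge. This gives
$$U_{j+1}(v)\le\frac1\beta\,\mathbb E\log\sum_{\mathsf T}\exp\Big(\beta\big[(1+\varepsilon)W_j(\mathsf T)-\lambda h(\mathsf T)+Cw_j(n+1)\big]\Big), \tag{13}$$
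where $W_j(\mathsf T)$ is the total mark of the $n$ block $j$ points.

**Step 2: from skeletons to chains.** Use normal coordinates with $v=\Psi(t,0)$. If $v=0$, take any unit $u\in\mathcal C$.

In the tree case, root $\mathsf T$ at the first terminal and call the path to the second terminal the *spine*. Order the children of each vertex so that a child on the spine comes last. The depth-first walk from the first terminal to the second crosses spine edges once, and all other edges once in each direction. Let $\pi$ be the chain of block $j$ points in order of first visit, written in normal coordinates.

From a junction $z$, move to its first child. Then move repeatedly to the last child until reaching a vertex $x(z)$ that is not a junction. This vertex is a block $j$ point. These routes avoid the spine. They are edge-disjoint, because the first and last children of a junction are different.

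Apply (10) and Lemma 5(ii) to the spine. Apply Lemma 5(iii) to half the cost of the other edges, and spend the other half on the routes. We obtain
$$\frac\lambda{w_j}\big(h(\mathsf T)-h(v)\big)\ge(1-\varepsilon)\mathcal E_R(\pi)+c\sum_{\text{junctions }z}\frac\lambda{w_j}|z-x(z)|.$$
The same bound holds in the directed case, with no junctions.

Given $\pi$, a skeleton is determined by an ordered tree with labelled vertex types and by the junction positions. There are at most $C^{n+1}$ such trees. For each junction, the sum of $e^{-c\beta\lambda|z-x(z)|}$ over grid positions $z$ is at most $C_\varepsilon$. So the sum in (13) is at most
$$e^{-\beta\lambda h(v)}\sum_{\pi:0\to(t,0)}\exp\Big(\frac\varepsilon8\big[(1+\varepsilon)W(\pi)-(1-\varepsilon)\mathcal E_R(\pi)\big]+C_\varepsilon(\#\pi+1)\Big),$$
where the mark measure is now $m_j$.

**Step 3: energy and entropy.** Split $(1-\varepsilon)\mathcal E_R=(1-2\varepsilon)\mathcal E_R+\varepsilon\mathcal E_R$. By Jensen's inequality,
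$$\frac{U_{j+1}(v)+\lambda h(v)}{w_j}\le\mathbb E\sup_\pi\Big[\frac{1+\varepsilon}{1-2\varepsilon}W(\pi)-\mathcal E_R(\pi)\Big]+\frac8\varepsilon\log\mathbb E\sum_\pi e^{C_\varepsilon(\#\pi+1)-\varepsilon^2\mathcal E_R(\pi)/8}.$$
Take $R$ large. Lemma 4(a) with $b=2\Lambda$, together with (2), bounds the first term by $((1+C\varepsilon)\mu_j+1)t+1$. Lemma 2 bounds the second by $C_\varepsilon(t+1)$, with a constant independent of $\Lambda$ and $R$. By (9),
$$U_{j+1}(v)\le-\lambda h(v)+\lambda\sigma_j^2\big((1+C\varepsilon)\mu_j+C_\varepsilon\big)\mathcal S[h](v)+C_\varepsilon w_j .$$
Choose $\varepsilon$ with $(1+\varepsilon)(1+C\varepsilon)\le1+\delta$, and put $C_*=2C_\varepsilon+2$. Then $C_\varepsilon w_j\le w_{j+1}$. For small $\sigma_*$, (8) gives (11) for $j+1$. ∎

## 6. The lower bound

Let $\Diamond(x,y)$ be the open *diamond* of points $z$ for which both angles $\angle zxy$ and $\angle zyx$ are less than $\pi/4$. Fix $r\ge1$. A polygonal path is *separated* if the diamonds of its steps are pairwise disjoint and its vertices are at mutual distance at least $r$. A separated path from $x$ to $y$ is *good* if:

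- its steps lie in $\Omega$;
- its interior vertices and the diamonds of its steps lie in $\Diamond(x,y)$;
- each endpoint is at distance at least $2r$ from all other vertices.

**Gluing.** Suppose that every $x_{i+1}-x_i$ makes an angle at most $\pi/12$ with a unit vector $u$. Then any concatenation of good paths from $x_i$ to $x_{i+1}$ is separated.

Indeed, for $z\in\Diamond(x_i,x_{i+1})$, both $z-x_i$ and $x_{i+1}-z$ make an angle at most $\pi/3$ with $u$. So these diamonds lie in disjoint slabs orthogonal to $u$, each of width at least $r$. Interior vertices stay at distance at least $r$ from the faces of their slab.

**Proposition 7.** *Fix a flow, $\delta\in(0,1)$ and $r\ge1$. Let $\bar h$ be either $0$ or $|\cdot|_1$. Assume that $\bar h\le H_0$ on $\Omega$ and $\bar h\le H_{\tau_*}$ on $\Omega\setminus\mathcal C$. There is $C_*$, and for each $\Lambda\ge C_*$ there are $\sigma_*>0$ and $C_\Lambda$, such that the following holds for all $\nu,w_0,k,\lambda$.*

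*Suppose that $\max_{j<k}\sigma_j\le\sigma_*$ and $(1-\delta)\theta-C_*\zeta\ge\tau_*\lambda^q$. Then for each $v\in\Omega$ with $|v|\ge2r$ there is a good path $\pi$ from $0$ to $v$, determined by the points in $\Diamond(0,v)$. Its Euclidean length is at most $|v|\exp(C_\Lambda\zeta\lambda^{-q})$, and*
$$\mathbb E\big[W(\pi)-\lambda\bar h(\pi)\big]\ge-\lambda H_{\tau_*}(v)-C_*w_k .$$

*Proof.* Take $\varepsilon$ small in terms of $\delta$. With the constants of Lemma 4(b), put
$$D=18C_1/\varepsilon+2,\qquad C_*=\max\big(D,C_2(\varepsilon,D)\big),\qquad\chi_j=\big((1-\delta)\mu_j-C_*\big)^+ .$$
Let $\tau_0=0$ and $\tau_{j+1}=\min(\tau_*,\tau_j+\sigma_j^2\chi_j)$. Then $\tau_k=\tau_*$.

By induction on $j$ we construct, for all admissible $v$, a good path determined by the points of blocks below $j$ in $\Diamond(0,v)$. Its length is at most $|v|\exp(C_\Lambda\sum_{i<j}\sigma_i^2)$, and
$$\mathbb E\big[W(\pi)-\lambda\bar h(\pi)\big]\ge-\lambda H_{\tau_j}(v)-Dw_j. \tag{14}$$
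For $j=0$, or for $v\notin\mathcal C$, use the straight segment. If $\chi_j=0$, the path for $j$ also works for $j+1$.

**The coarse path.** Now let $v\in\mathcal C$ and $\chi_j>0$, so that $1\le\mu_j\le C\Lambda^q$. Use normal coordinates for $h=H_{\tau_j}$, with $v=\Psi(t,0)$. Let $T$ be the integer power of $2$ with
$$C_1\Lambda/\varepsilon\le\mu_jT<2C_1\Lambda/\varepsilon .$$
Only finitely many values of $T$ can occur, so one $R$ works for all of them in Lemma 4(b), with $b=\Lambda$.

Put $n=(\lfloor t/T\rfloor-8)^+$. On each interval $[(4+i)T,(5+i)T]$, $0\le i<n$, take a maximizing $R$-tame chain of block $j$ from Lemma 4(b), breaking ties measurably. Join these chains to $0$ and $v$ by two straight end steps. If $n=0$, use the single step $v$. Call the resulting path, in the original coordinates, $\Gamma$. Replace each step of $\Gamma$ by the path given by the induction hypothesis.

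**Geometry.** The case $n=0$ is immediate, so let $n\ge1$. Each step of $\Gamma$ makes an angle $O(R\sigma_j)$ with $u$ and has length at least $\ell\min(1/R,4T)$. For small $\sigma_*$, the steps therefore lie in $\Omega$, have length at least $2r$, and satisfy the gluing condition. The length of $\Gamma$ is at most $(1+CR^2\sigma_j^2)|v|$, which gives the length bound.

Each tame chain has length at most $2\ell T$. The chain and its diamonds thus lie within distance $2\ell T$ of its starting point. That point is on the segment $[0,v]$, at distance at least $4\ell T$ from both ends. So they lie in $\Diamond(0,v)$, as do the diamonds of the two end steps.

The end steps have length at least $4\ell T\ge2r$. With the induction hypothesis on these steps, this gives the endpoint condition. The refined path is therefore good, and it depends only on points in $\Diamond(0,v)$.

**Value.** The lighter blocks are independent of $\Gamma$. Apply (14) to each step, and then use (10) and Lemma 5(i). In units of $w_j$, each tame chain contributes at least the expectation in Lemma 4(b). By the choice of $T$ and $\varepsilon$, this is at least $(1+\varepsilon)\chi_jT$. Hence
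$$\mathbb E\big[W(\pi)-\lambda\bar h(\pi)\big]\ge-\lambda h(v)+w_j\big[(1+\varepsilon)\chi_j\,nT-2D\big].$$
We have $nT\ge t-9T$ and $(1+\varepsilon)\chi_j\le\mu_j$. Also $9T\mu_j+2D\le(D-2)\Lambda+2D\le D\Lambda$. So the right side is at least
$$-\lambda h(v)+(1+\varepsilon)\chi_jw_jt-Dw_{j+1}.$$
By (9) and (8), this gives (14) for $j+1$. ∎

**Lemma 8.** *Let $r\ge r_0(d)$, and let $\pi$ be a separated path from $0$ with $n$ steps and $\ell^1$-length $|\pi|_1$. There is a self-avoiding lattice path from $0$, with at most $|\pi|_1+Cn$ sites, that contains $\lfloor x\rfloor$ for every vertex $x$ of $\pi$.*

*Proof.* No step meets the diamond of another step. So if points on two different steps are within distance $\gamma$, each is within $\sqrt2\gamma$ of an endpoint of its own step. When $4\gamma<r$, these endpoints coincide.

Follow each step by a monotone lattice path within distance $\sqrt d$ of it. Let $V_i$ be the lattice cube of radius $10d$ about $\lfloor x_i\rfloor$, where $x_i$ is the $i$th vertex. For large $r$, the cubes are far apart, and $V_i$ meets only the lattice paths of the steps adjacent to $x_i$. Different lattice paths meet only in the interiors of the cubes.

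For each interior vertex, consider the stretch from the first entrance into $V_i$ to the last exit. Replace it by a self-avoiding path in $V_i$ through the centre, with the same ends. Such a path exists because $V_i$ is a $2$-connected graph. ∎

## 7. Proofs of the theorems

Monotonicity of $\bar F$ gives $a(w)\le C(J(w)-J(w/2))$. Also $wJ'(w)=a(w)$ almost everywhere. So $J$ is slowly varying if and only if $a=o(J)$.

In Sections 7.1–7.5 assume that $J$ is unbounded and slowly varying. Then $b_n\to\infty$, $A_n\to\infty$ and $\bar F(w)\le w^{-d+o(1)}$.

### 7.1 Truncation and concentration

Since $(b_n/2n)^q\le a(b_n/2)=o(A_n^q)$, we have $b_n=o(nA_n)$. We claim that
$$n^d\,\mathbb E[X;X>b_n]=o(nA_n). \tag{15}$$
Fix $\delta\in(0,1)$ and put $u=\delta nA_n$. For large $n$, the left side is at most $u+n^d\int_u^\infty\bar F$.

For $s\ge b_n$ we have $a(s)\le(s/n)^q$, so $J(u)\le2A_n^q$. Let $\eta=\sup_{s\ge u}a(s)/J(s)$, which tends to $0$. For $s\ge u$ we then have $a(s)\le2\eta A_n^q(s/u)^\eta$. Substituting in $\bar F(s)=s^{-d}a(s)^{(d+1)/2}$ gives
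$$n^d\int_u^\infty\bar F\le C\eta\,\delta^{1-d}nA_n .$$
Since $\delta$ is arbitrary, (15) follows.

Let $Z$ be $L(nx)$, $M_n$ or $N_n$, and let $Z^b$ be its value for the weights $X_z\wedge b$. Setting one weight to zero lowers $Z^b$ by at most that weight, and only if its site lies on a fixed maximizer. So $Z^b/b$ is self-bounding. By [BLM, Corollary 3.7 and Theorem 6.12],
$$\operatorname{Var}Z^b\le b\,\mathbb EZ^b,\qquad\mathbb P\big(|Z^b-\mathbb EZ^b|\ge\varepsilon\mathbb EZ^b\big)\le2e^{-\varepsilon^2\mathbb EZ^b/(3b)}. \tag{16}$$
By (15), $\mathbb E|Z-Z^{b_n}|=o(nA_n)$. Once we know that $\mathbb EZ\asymp nA_n$, it follows that $Z/\mathbb EZ\to1$ in $L^1$. So it suffices to study the means.

### 7.2 Coupling and choice of blocks

Fix $w_*\ge1$ with $\bar F(w_*)\le1/2$. Define $\nu$ on $(w_*,\infty)$ by $\nu(w,\infty)=-\log(1-\bar F(w))$. We may assume that $X_z1_{X_z>w_*}$ is the largest mark in $z+[0,1)^d$ of a Poisson process with intensity $\mathrm{Leb}\otimes\nu$, or $0$ if there is none.

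Let $\Lambda$ be a power of $2$. Choose $w_0\in[w_*,\Lambda w_*)$, and let $k$ be least with $w_k\ge b_n$. Then $a(w_j)\le\alpha_j\le2a(w_j)$. If $\log w_0$ is uniformly distributed, the mean of $\zeta$ is at most $2A_n^q/\log\Lambda$. Fix $w_0=w_0(n)$ for which $\zeta$ obeys this bound. For fixed $\Lambda$ and $n\to\infty$,
$$\zeta\le\frac{2A_n^q}{\log\Lambda},\qquad\max_{j<k}\alpha_j=o(A_n^q),\qquad w_k=o(nA_n),\qquad cA_n^q\le\theta\le C\Lambda^qA_n^q . \tag{17}$$

Only the lower bound on $\theta$ needs an argument. By (2), $\alpha_j\mu_j=\mu(\nu|_{(w_j,w_{j+1}]})$. Lemma 3 then gives $\theta\ge c\sum\alpha_i'$, summed over the dyadic classes of $\nu$ in $(w_0,w_k]$. Subadditivity of $x\mapsto x^{2/(d+1)}$ gives
$$J(w_k)-J(w_0)\le C\sum\alpha'_i+Ca(w_k).$$
Since $a(w_k)=o(J(w_k))$, the bound follows, with $c$ independent of $\Lambda$.

Now fix a flow and a small $\delta$. By (17), $C_*\zeta\le\delta\theta$ for all large $\Lambda$ and then all large $n$. Propositions 6 and 7 therefore apply with $\lambda=\lambda_+$ and $\lambda=\lambda_-$ respectively, where
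$$\lambda_\pm=\big((1\pm2\delta)\theta/\tau_*\big)^{1/q}.$$

For a fixed integer $r$, call a site $z$ *retained* if $X_z\in(w_0,w_k]$ and $X_z>X_{z'}$ whenever $0<|z'-z|_1\le r$. Consider the maximal weight of unretained sites in an animal of size $O(n)$ containing $0$. Its mean is $o(nA_n)$, for the following reasons.

- Weights at most $w_0$ contribute $O(n)$.
- Weights above $w_k$ are covered by (15).
- Let $Y_z=X_z$ if some such $z'$ has $X_{z'}\ge X_z$, and $Y_z=0$ otherwise. Then $\mathbb P(Y_z>w)\le C_r\bar F(w)^2$, and the $Y_z$ are i.i.d. on each coset of $(2r+1)\mathbb Z^d$. For i.i.d. weights $Y$, Martin [M1] proved $\mathbb EN_n\le Cn\int_0^\infty\mathbb P(Y>w)^{1/d}dw$. This integral is finite here, so each coset contributes $O(n)$.

### 7.3 Last passage times

**Upper bound.** Let $P_\delta=I+\delta\mathbf 1\mathbf 1^{\mathsf T}$, $\mathcal C=\{v:P_\delta v\ge0\}$ and $\tau_*=1$. By (7),
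$$H_\tau(v)=-\omega(\tau+\delta)(\det P_{2\delta})^{-1/d}\,\Pi(P_{2\delta}v)$$
is a flow on $\Omega=\{v:P_{2\delta}v>0\}$, with $H_0\le0$.

Take $r\ge d+1/\delta$. Along a directed lattice path, list the Poisson points that represent the retained sites. Consecutive differences have all coordinates at least $-1$ and coordinate sum at least $r-d$, so they lie in $\mathcal C$. Add the endpoints $-r\mathbf 1$ and $nx+r\mathbf 1$. Proposition 6 gives
$$\mathbb EL(nx)\le\lambda_+n\,\omega(1+\delta)\,\Pi(P_{2\delta}x)+o(nA_n).$$

**Lower bound.** Let $\Omega=(0,\infty)^d$, $\mathcal C=\{v\ge0:\Pi(v)\ge\delta|v|_1\}$, $\tau_*=1$ and $\bar h=0$. Put
$$H_\tau(v)=\delta'|v|_1-\omega(\tau+\delta)\Pi(v),\qquad\delta'=\omega(\delta)+\delta\,\omega(1+\delta).$$
This is a flow, with $H_0\ge0$ on $\Omega$ and $H_1\ge0$ on $\Omega\setminus\mathcal C$. For $r>\sqrt d$, the vertices of a good path occupy distinct cells, in increasing order. Proposition 7 gives
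$$\mathbb EL(nx)\ge\lambda_-n\big(\omega(1)\Pi(x)-\delta'|x|_1\big)-o(nA_n).$$
Note that $\delta'\to0$ as $\delta\to0$.

### 7.4 Animals and paths

**Upper bound.** Take $\tau_*=(1-\delta)\tau_\square$ and a smooth, symmetric, positively curved $K\subset[-1,1]^d$ with $\tau(K)>\tau_*$. Its flow has $H_0\le|\cdot|_1$.

An animal with at most $n$ sites has at most $1+Cn/r$ retained sites. Attach their Poisson points to a spanning tree of the animal. For large $r$ and $n$, this gives a connection from $0$ to $0$ of $\ell^1$-length at most $(1+\delta)n$. By Proposition 6,
$$\mathbb EM_n\le\mathbb EN_n\le(1+\delta)\lambda_+n+o(nA_n).$$

**Lower bound.** Take such a body $K\supset[-1,1]^d$ with $\tau(K)\le(1+\delta)\tau_\square$. It shrinks to the origin, so we can choose $\tau_*<\tau(K)$ with $H_{\tau_*}(\mathrm e_1)\le\delta$.

Apply Proposition 7 with $\bar h=|\cdot|_1$, with $r$ large in terms of $\delta$, and with $v=\eta n\mathrm e_1$. By (17), the path satisfies $|v|\le|\pi|_1\le C'|v|$, where $C'$ is independent of $n$ and $\eta$. Choose $\eta=\delta/C'$. For large $n$,
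$$\mathbb EW(\pi)\ge\lambda_-\mathbb E|\pi|_1-\delta\lambda_-|v|-C_*w_k\ge(1-2\delta)\lambda_-\mathbb E|\pi|_1 .$$

The corresponding paths from $iv$ to $(i+1)v$ are i.i.d. up to translation. Concatenate them until the total $\ell^1$-length first exceeds $(1-2\delta)n$. The result is separated, has $\ell^1$-length at most $(1-\delta)n$, and has at most $n/r$ steps. Lemma 8 turns it into a self-avoiding path with at most $n$ sites. Wald's identity, applied to both weight and length, gives
$$\mathbb EM_n\ge(1-2\delta)^2\lambda_-n .$$

### 7.5 Proof of Theorem 2(i)

Sections 7.3 and 7.4 show the following. Fix $x\in(0,\infty)^d$ and $\delta>0$. For every sufficiently large power of two $\Lambda$, and then for all large $n$,
$$\frac{\mathbb EL(nx)}{n\,\theta^{1/q}\omega(1)\Pi(x)},\quad\frac{\mathbb EM_n}{n(\theta/\tau_\square)^{1/q}},\quad\frac{\mathbb EN_n}{n(\theta/\tau_\square)^{1/q}}\ \in[1-\delta,1+\delta]. \tag{18}$$
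By (17), all these means have order $nA_n$. Dividing by the first ratio at $x=\mathbf 1$ eliminates $\theta$. Since $\omega(1)=\sqrt d\,q^{1/q}$, Section 7.1 completes the proof. ∎

### 7.6 Proof of Theorem 1

Now $a$ is slowly varying. Karamata's theorem gives $a=o(J)$, so (18) applies.

Fix $\Lambda$. As $w_j\to\infty$, we have $m_j\to m^\Lambda$ weakly and $\alpha_j\log\Lambda\sim J(w_{j+1})-J(w_j)$. Lemma 4(c) and $J(\infty)=\infty$ then give
$$\theta\sim\frac{\mu(m^\Lambda)}{\log\Lambda}\,J(b_n).$$

The sequence $y_n=\big(\mathbb EL_n/(\omega(1)nA_n)\big)^q$ does not depend on $\Lambda$. By (18), for every large power of two $\Lambda$, its lower and upper limits are within factors $(1\pm\delta)^q$ of $\mu(m^\Lambda)/\log\Lambda\in(0,\infty)$. Since $\delta$ is arbitrary, $y_n$ and $\mu(m^\Lambda)/\log\Lambda$ converge to the same limit in $(0,\infty)$. Monotonicity of $\mu(m^\Lambda)$ removes the restriction to powers of two.

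This proves the existence of $\kappa_d$, for instance by taking Pareto weights. With Theorem 2(i), it also proves the $L^1$ statements.

Suppose next that $\bar F(w)\sim cw^{-d}$. Then $J(b_n)\sim c^{2/(d+1)}\log n$. Choose $1/d<s<1/q$ and put $b=n(\log n)^s$. Then
$$\mathbb P(Z\ne Z^b)=O\big((\log n)^{-sd}\big),\qquad \mathbb EZ^b\sim\mathbb EZ,\qquad\mathbb EZ^b/b\asymp(\log n)^{1/q-s}.$$
This probability and the tail bound in (16) are both summable along $n=\lfloor\gamma^i\rfloor$, for every $\gamma>1$. The Borel–Cantelli lemma gives almost sure convergence along these sequences. Use monotonicity in $n$ and let $\gamma\downarrow1$. ∎

### 7.7 Proof of Theorem 2(ii)

If $J$ is bounded, then (1) and the superadditive ergodic theorem give a linear law of large numbers. If $J$ is unbounded and slowly varying, part (i) applies.

Otherwise, $a(w)\ge\delta J(w)$ for some $\delta>0$ along a sequence $w\to\infty$. Along it, put $n=\lceil\bar F(w)^{-1/d}\rceil$. The first estimate in (1), applied to $X\wedge w$, and superadditivity give
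$$\mathbb EL_n^w\le CnJ(w)^{1/q}\le C_\delta w.$$
The probability that no weight in $[0,n]^d$ exceeds $w$ tends to $1/e$. By Markov's inequality, eventually
$$\mathbb P(L_n\le10C_\delta w)\ge1/4 .$$

On the other hand, fix an integer $p$ and place $p$ disjoint cubes of side $\lfloor n/p\rfloor$ along the diagonal. With probability bounded away from $0$, each contains a weight exceeding $w$, and then $L_n\ge pw$. For $p>20C_\delta$, these two estimates rule out $L_n/c_n\to1$ in probability, whatever the constants $c_n$. ∎
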